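# Counting Blanks in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex cake in $\mathbb R^d$ carries $m$ non-overlapping convex toppings. It must be cut into convex pieces so that every topping stays whole and gets a piece of its own. In the plane, $2m-5$ blank pieces suffice. We determine how the exponent of $m$ grows with the dimension in two cases. (1) For general convex toppings the worst case is $m^{\Theta(d)}$. (2) For simplices it is $m^{d^{1/2+o(1)}}$. The second result holds for binary space partitions. It lowers the exponent $d-1$ of Paterson and Yao to $\sqrt d\,\log^{O(1)}d$, which is optimal up to the logarithmic factor.

## Introduction

Let $C\subset\mathbb R^d$ be a convex body, the *cake*. Let $Z_1,\dots,Z_m\subseteq C$ be convex bodies with disjoint interiors, the *toppings*. We look for a partition of $C$ into interior-disjoint convex bodies $Z'_1,\dots,Z'_{m+b}$ with $Z_i\subseteq Z'_i$ for $i\le m$. The last $b$ pieces are the *blanks*. Akopyan and Segal-Halevi [2], building on Edelsbrunner, Robison and Shen [7], showed that for $d=2$ and $m\ge3$ the worst case is exactly $b=2m-5$. What happens in higher dimensions?

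The question is close to a classical one in computational geometry. A *binary space partition* (BSP) cuts space by a hyperplane and then cuts each side recursively. Its *cells* are the final open regions, and its *size* is their number. Paterson and Yao [13] showed that, for $d\ge3$, any $m$ non-crossing $(d-1)$-simplices admit a BSP of size $O(m^{d-1})$ whose cells avoid them. A construction of Chazelle [5] shows that $\Omega(m^2)$ cells can be necessary. As far as we know, these are still the best published general bounds; see the survey [15].

We fix $d$, let $m$ grow, and prove the following.

**1.** The toppings are arbitrary convex bodies. Then $O_d(m^{2d})$ blanks always suffice, and for $d\ge14$ some arrangements need $\Omega_d(m^{\lfloor (d-2)/6\rfloor})$.

**2.** The toppings are simplices. Then $O_d(m^{c\sqrt d\log^c d})$ blanks always suffice, where $c$ is an absolute constant. For $d\ge3$ some arrangements need $\Omega_d(m^{\sqrt{2d}-2})$.

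**2'.** The bounds of case 2 also hold for the size of a BSP of $m$ simplices with disjoint relative interiors. Nothing is assumed about their shapes, sizes or coordinates.

The exponent is thus tight up to a constant factor in case 1, and up to a polylogarithmic factor in cases 2 and 2'. The main result is the upper bound in 2 and 2'. Case 1 shows that it fails for toppings of unbounded complexity. Section 1 treats case 1, and Section 2 treats cases 2 and 2'.

Both lower bounds use the fact that a piece meets the interior of at most one topping. We exhibit many *witness* points, of which such a convex set can contain only a few. For the main upper bound, we reduce from simplices to flats and split the flats at codimension about $\sqrt d$. Each class is then removed by a reweighting procedure whose choices have a short description.

## 1. Convex Cake and Convex Toppings

**Theorem 1.1.** *Any $m$ convex toppings in a convex cake in $\mathbb R^d$ admit a partition with $b=O_d(m^{2d})$ blanks. Moreover, for $d\ge 8$ and every $m$, there is an arrangement in which every partition has $m+b=\Omega_d(m^{\lfloor(d-2)/6\rfloor})$ pieces.*

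The toppings in the lower bound are the cells of a power diagram, perturbed according to a tournament.

### 1.1 Lower bound

Put $p=\lfloor(d-2)/6\rfloor$ and $q=2p+1$. We work in the space of pairs $(f,g)$ of real polynomials with $\deg f\le q-1$ and $\deg g\le2q-2$. Its dimension is $6p+2\le d$. Extra dimensions are handled by taking products with a cube.

By a theorem of Erdős [8], there is a tournament on some $[L]=\{1,\dots,L\}$ in which every set of at most $q$ vertices is beaten by a single further vertex. Let $e_{ss'}$ be $1$ if $s$ beats $s'$, $-1$ if $s'$ beats $s$, and $0$ if $s=s'$.

The witnesses are the $N^q$ points $(f,f^2)$, where all $q$ coefficients of $f$ lie in $[N]$. The cake is a large cube around them. With $M=qL^qN$, these polynomials map $[L]$ into $[M]$. For $(s,y)\in[L]\times[M]$ define the affine function
$$u_{s,y}(f,g)=y^2-2yf(s)+g(s).$$
At a witness it equals $(y-f(s))^2$. With $\eta=1/(2N^q)$, let
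$$Z_{s,y}=\{w\in C:\ u_{s,y}(w)\le u_{s',y'}(w)+\eta e_{ss'}\text{ for all }(s',y')\ne(s,y)\}.$$
Any two of these sets lie on opposite sides of a hyperplane. Those with nonempty interior are the toppings. There are $O_d(N)$ of them.

For a set $X$ of witnesses, let $A(X)$ be the set of $s\in[L]$ at which all polynomials of $X$ agree. If $|X|\ge2$, then $|A(X)|\le q-1$.

**Lemma 1.2.** *Suppose $s\in A(X)$ beats every other member of $A(X)$, and let $y$ be the common value at $s$. Then the centroid of $X$ is interior to $Z_{s,y}$.*

*Proof.* At the centroid, $u_{s',y'}$ is the average of the integers $(y'-f(s'))^2$ over $X$. It vanishes if $s'\in A(X)$ and $y'$ is the common value at $s'$. Otherwise it is at least $N^{-q}>\eta$. So all inequalities defining $Z_{s,y}$ hold strictly. ∎

Suppose a piece contains a set $X_0$ of more than $M^{p+1}$ witnesses. For $l=1,\dots,p+1$, choose $s_l$ beating all of $A(X_{l-1})$. Let $X_l$ be a largest subset of $X_{l-1}$ with a common value at $s_l$. Each $X_l$ has at least two elements, and the $s_l$ are distinct.

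In step $l$, either $A(X_l)=A(X_{l-1})\cup\{s_l\}$, or $A$ gains at least two elements. In the first case, Lemma 1.2 shows that the piece meets the interior of some $Z_{s_l,y}$. This can happen in at most one step. Hence $|A(X_{p+1})|\ge 2(p+1)-1=q$, a contradiction.

So there are at least $N^q/M^{p+1}=\Omega_d(N^p)$ pieces. To get exactly $m$ toppings, slice some of them by hyperplanes. ∎

### 1.2 Upper bound

Separate each pair of toppings by a hyperplane. Let $Z_i'$ be the intersection of $C$ with the $m-1$ resulting halfspaces that contain $Z_i$. The $\binom m2$ hyperplanes cut $C$ into $O_d(m^{2d})$ regions, and each $Z'_i$ is a union of some of them. The other regions are the blanks. ∎

## 2. Convex Cake and Simplicial Toppings

In this section $c$ is a sufficiently large absolute constant, and $q$ is the largest integer with $q(q+1)/2\le d$. Thus $q\ge\sqrt{2d}-2$.

**Theorem 2.1.** *Any $m$ simplicial toppings in a convex cake in $\mathbb R^d$, $d\ge2$, admit a partition with $b=O_d(m^{c\sqrt d\log^cd})$ blanks. Moreover, for every $m$ there is an arrangement in which every partition has $m+b=\Omega_d(m^q)$ pieces.*

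**Theorem 2.2.** *Any $m$ simplices in $\mathbb R^d$, $d\ge 2$, of arbitrary dimensions and with disjoint relative interiors, admit a BSP of size $O_d(m^{c\sqrt d\log^cd})$ whose cells avoid all their faces of dimension less than $d$. Size $\Omega_d(m^q)$ can be necessary, even for $(d-1)$-simplices.*

The upper bound of Theorem 2.2 implies that of Theorem 2.1. Each cell lies inside a topping or misses all toppings, and the cells of the second kind, intersected with $C$, give the blanks. By triangulating, the same bound holds for polytopes with $O_d(1)$ vertices.

### 2.1 Lower bound

We adapt Chazelle's hyperbolic paraboloid [5], using one copy for each pair of coordinates. As before, we may assume $d=q(q+1)/2$. Use coordinates $x_s$ for $s\in[q]$ and $z_{st}=z_{ts}$ for $s\ne t$.

For $\sigma\in[N]^q$, put $x_0=0$ and $x_t=\sigma_t+x_{t-1}/(8N)$, so that $\sigma_t\le x_t<\sigma_t+1/4$. The witness of $\sigma$ has these $x$-coordinates and $z_{st}=x_sx_t$. If $\sigma$ and $\sigma'$ first differ at $s$, then $x_t=x_t'$ for $t<s$ and $x_t\ne x_t'$ for $t\ge s$.

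For $s\in[q]$, $y\in[N]+\{\frac13,\frac23\}$ and signs $e=(e_t)_{t>s}$, define
$$R_{s,y,e}=\{x_s=y,\quad z_{st}=yx_t\ (t<s),\quad e_t(z_{st}-yx_t)>0\ (t>s)\}.$$
These $O_d(N)$ sets are pairwise disjoint. For equal $s$ this is clear. For $s<t$, a set with index $s$ has $z_{st}\ne x_sx_t$, while a set with index $t$ has $z_{st}=x_sx_t$.

At parameter $\tau$ on the segment between two witnesses, the quantity $z_{st}-x_sx_t$ equals $\tau(1-\tau)$ times the product of the differences of the endpoints in coordinates $s$ and $t$. Let $s$ be the first index where the witnesses differ. The segment crosses at least two hyperplanes $x_s=y$, and each crossing point lies in some $R_{s,y,e}$. Mark two such points for each pair of witnesses.

Each $R_{s,y,e}$ is affinely a product of an open orthant and a vector space. So its finitely many marked points lie in a simplex contained in it. Enlarge these disjoint simplices slightly, to disjoint $d$-simplices containing them in their interiors. These are the toppings, padded with tiny simplices to reach the number $m$.

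Every segment between witnesses meets the interiors of two toppings, so at least $N^q$ pieces are needed. The same argument applies to the closed cells of a BSP that avoids the facets of the toppings. This proves both lower bounds. ∎

### 2.2 Upper bound part A: From simplices to flats

We may assume that $d$ exceeds any given absolute constant, since an arrangement of $O_d(m)$ hyperplanes gives size $O_d(m^d)$. Put
$$D=d+1,\qquad K=20\sqrt D,\qquad r=2^{D^4}.$$
We write $\tilde O(X)$ for a quantity at most $X\log^{O(1)}D$. All unsubscripted implied constants are absolute. The core of the proof is the following statement.

**Proposition 2.3.** *Let $\Delta$ be a $d$-simplex. Let $F_1,\dots,F_n$, $n\le r^2$, be flats of dimension less than $d$ that meet $\operatorname{int}\Delta$ in pairwise disjoint nonempty sets. Then $\Delta$ has a BSP of size $r^{\tilde O(K)}$ whose cells avoid the flats and have $D^{O(1)}$ facets each.*

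We first deduce Theorem 2.2 from it.

**Weighted flats.** Take any finite number of such flats, with total weight $W$. We claim that $\Delta$ has a BSP of size $B=r^{\tilde O(K)}$ in which each cell lies in a simplex $\Delta'\subseteq\Delta$ whose interior meets flats of weight at most $W/r$.

Evaluate the $k$ equations of a flat of codimension $k$ at the $D$ vertices of a simplex. The signs of the maximal minors of this matrix determine whether the flat meets the open simplex. These minors are at most $2^D$ polynomials of degree at most $D$ in the vertex coordinates. Now $s$ polynomials of degree at most $D$ in $v$ variables have $(O(Ds))^v$ sign patterns [12, §6.2]. So the sets of flats met by open simplices form a system of VC-dimension $O(D^3)$.

By the $\varepsilon$-net theorem [10], there is a subfamily of $O(D^3r\log r)\le r^2$ flats such that any open simplex avoiding it meets weight at most $W/r$. Apply Proposition 2.3 to this subfamily. Each cell has $D^{O(d)}$ vertices. Triangulate it using these vertices, and cut it by all the hyperplanes they span. This gives $D^{O(d^3)}\le r$ subcells, each inside a simplex of the triangulation. The claim follows.

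**Disjoint simplices.** Suppose the given simplices are pairwise disjoint, and start with a large simplex $\Delta$ around them. If a given simplex has $f\ge1$ faces of dimension less than $d$ meeting $\operatorname{int}\Delta$, give it weight $r^f$. If it has none, give it weight $0$.

For each simplex of positive weight, choose a minimal such face. Its relative boundary misses $\operatorname{int}\Delta$, so it agrees with its affine hull inside $\operatorname{int}\Delta$. Hence the claim applies to these affine hulls.

Recompute the weights in a resulting simplex $\Delta'$. The simplices whose chosen face still meets $\operatorname{int}\Delta'$ contribute at most $W/r$. Every other weight has dropped by a factor of at least $r$. So the new total is at most $2W/r$.

Recurse in $\Delta'$, restricting its BSP to the cell it contains. The initial weight is at most $mr^{2^D}$, so the weight is zero after $\log_{r/2}m+O_d(1)$ rounds. The size is therefore $O_d(B^{\log_{r/2}m})=O_d(m^{\tilde O(K)})$.

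**Touching simplices.** If only the relative interiors are disjoint, shrink each simplex towards its centroid by a factor tending to $1$. Along a subsequence, the BSP trees coincide and the normalized equations of their cuts converge. If an open cell of the limit BSP met a face, the approximating cells would eventually meet the shrunken face. So the limit BSP works. ∎

It remains to prove Proposition 2.3. In barycentric coordinates, $\operatorname{int}\Delta$ is the positive orthant of $\mathbb R^D$ up to scaling, and the flats are linear subspaces. Part B handles the flats of codimension at least $\sqrt D$. Parts C and D handle the rest. Overlaying the two BSPs proves the proposition.

Both BSPs are built by *procedures* of the following kind. Every current cell carries a *transcript*, which is a sequence of messages. In a *stage*, the cell is cut by $D^{O(1)}$ hyperplanes that depend **only on its transcript**. Each resulting cell may then append messages, which may depend on the cell and on its whole history.

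**Lemma 2.4.** *A procedure with $D^{O(1)}$ stages and at most $\mathcal N$ final transcripts produces at most $\mathcal N D^{O(d)}$ cells, each with $D^{O(1)}$ facets.*

*Proof.* A final transcript determines all the $D^{O(1)}$ hyperplanes used on the way to it. The final cells with this transcript are distinct cells of the arrangement of those hyperplanes in $\Delta$. ∎

So we need only $D^{O(1)}$ stages and $\exp(\tilde O(KD^4))$ transcripts. The hyperplanes of a stage come from the next lemma.

**Lemma 2.5.** *Let $Q\ne0$ be a positive semidefinite form on $\mathbb R^D$, and let $0<\xi<1$. There are $O(D^3/\xi)$ linear hyperplanes such that any $x,y$ in the same cell satisfy $Q(x)>0$ and $Q(x-\gamma y)\le\xi^2Q(x)$ for some $\gamma>0$.*

*Proof.* Write $Q=\sum\ell_a^2$ with independent linear forms $\ell_a$, and let $N=\lceil\sqrt D/\xi\rceil$. Use the hyperplanes $\ell_a=0$ and $\ell_a=(k/N)\ell_b$ for $a\ne b$ and integers $|k|\le N$. In a cell, one form $\ell_b$ has the largest absolute value and a fixed sign, and each ratio $\ell_a/\ell_b$ varies by at most $1/N$. Take $\gamma=\ell_b(x)/\ell_b(y)$. ∎

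Below, $\nu$ is a probability distribution on $[n]$ with full support. Unless indicated otherwise, $\mathbb E$ averages indices independently according to $\nu$. We identify quadratic forms with symmetric matrices.

### 2.3 Upper bound part B: Flats of high codimension

Here every $F_i$ has codimension $k_i\ge\sqrt D$. The first lemma is a subspace variant of the radial isotropic position of Barthe [3] and Forster [9]. That position was combined with boosting for point location in [11].

**Lemma 2.6.** *There are positive semidefinite forms $q_i$, vanishing on $F_i$, such that $Q=K\,\mathbb E q_i$ is nonzero and $q_i\preceq Q$ for all $i$.*

*Proof.* Let $A_i$ be a $k_i\times D$ matrix with orthonormal rows and kernel $F_i$. For $Q\succ0$ put
$$B_i=A_iQ^{-1}A_i^{\mathsf T},\qquad q_i=A_i^{\mathsf T}(I+B_i)^{-1}A_i .$$
Then $0\preceq q_i\preceq I$. The nonzero eigenvalues of $q_iQ^{-1}$ are those of $(I+B_i)^{-1}B_i$. Hence $q_i\preceq Q$ and $\operatorname{tr}q_i+\operatorname{tr}(q_iQ^{-1})=k_i$.

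By Brouwer's theorem, the map $Q\mapsto\varepsilon I+K\mathbb Eq_i$ has a fixed point in $\{\varepsilon I\preceq Q\preceq(K+\varepsilon)I\}$. At this point $\mathbb E\operatorname{tr}(q_iQ^{-1})\le D/K$, so $\mathbb E\operatorname{tr}q_i\ge\sqrt D-D/K>0$. Take a subsequential limit as $\varepsilon\to0$. ∎

Let $H$ be the least integer with $2^H\ge4K(\ln n+2)$. Then $2^H=O(KD^4)$ and $H=O(\log D)$.

A stage with input $\nu$ takes the forms of Lemma 2.6 and cuts by the hyperplanes of Lemma 2.5, with $\xi^2=2^{-H}$. Each resulting cell picks a point $x$ in it and gives $F_i$ the *score* $s_i=q_i(x)/Q(x)$. Thus
$$0\le s_i\le1,\qquad \mathbb Es_i=1/K,\qquad s_i\le2^{-H}\text{ if $F_i$ meets the cell}.\tag{1}$$
The last bound holds because $q_i(x)=q_i(x-\gamma y)\le Q(x-\gamma y)$ for $y\in F_i$.

We want to lower the weights of flats with high scores, but the new weights must be determined by the transcript. The next lemma describes scores approximately with few bits. It combines the mistake bound for learning quantum states [1] with a standard packing argument.

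**Lemma 2.7.** *Let $0\preceq\Pi_i\preceq I$ be $D'\times D'$ matrices, $D'\ge2$. Let $T\ge1$, $0<\alpha\le\tau$ and $0<\varepsilon<1$. Let $\mathcal F$ consist of the vectors $f_i=\min(\tau,T\operatorname{tr}\rho\Pi_i)$, where $\rho\succeq0$ has trace $1$. Put $v=\lceil16T\tau\alpha^{-2}\ln D'\rceil$. There is $\mathcal G\subseteq\mathcal F$ with $\ln|\mathcal G|=O(v\log(2v/\varepsilon))$ such that each $f\in\mathcal F$ is within $\alpha$ of some $\hat f\in\mathcal G$, except on indices of total $\nu$-measure at most $\varepsilon$.*

*Proof.* We first show that on any $N$ indices, $\mathcal F$ can be approximated within $\alpha/2$ by $(2N+1)^v$ vectors. Fix $\rho$. Keep a symmetric matrix $G$, initially $0$, and the guess $\sigma=e^G/\operatorname{tr}e^G$. The potential $\ln\operatorname{tr}e^G-\operatorname{tr}\rho G$ is nonnegative and starts at $\ln D'$.

Suppose that at one of the $N$ indices, $a=T\operatorname{tr}\sigma\Pi_i$ and $S=T\operatorname{tr}\rho\Pi_i$ differ by more than $\alpha/2$ after truncation at $\tau$. Add $\theta\Pi_i$ to $G$, where $|\theta|=\beta:=\alpha/(4\tau)$ and $\theta$ has the sign of $S-a$. The Golden–Thompson inequality says $\operatorname{tr}e^{X+Y}\le\operatorname{tr}(e^Xe^Y)$. Also $e^{\theta\Pi_i}\preceq I+(\theta+\theta^2)\Pi_i$. So the potential changes by at most $(\theta(a-S)+\theta^2a)/T$.

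- If $S>a$, then $a\le\tau$, and the change is at most $-\beta\alpha/(4T)$.
- If $S<a$, then $S+\alpha/2\le\min(a,\tau)$. The change is at most $\beta\big(S-(1-\beta)(S+\alpha/2)\big)/T\le-\beta\alpha/(4T)$.

Hence there are at most $v$ updates. The final guess is determined by their indices and signs, which proves the assertion.

Now suppose that $J\ge2$ members of $\mathcal F$ pairwise differ by more than $\alpha$ on sets of measure more than $\varepsilon$. With positive probability, $N=\lceil2\varepsilon^{-1}\ln J\rceil$ random indices exhibit such a difference for every pair. Thus $J\le(2N+1)^v$, which gives $\ln J=O(v\log(2v/\varepsilon))$. Let $\mathcal G$ be a maximal such family. ∎

We combine stages recursively, in the spirit of Schapire's boosting [14]. Put $\eta=1/(11H)$ and $g_h=(2-11\eta)^h/(2K)$.

**Lemma 2.8.** *For every $h\le H$ and every $\nu$, there is a procedure with $2^h$ stages and $\exp(\tilde O(h2^h))$ transcripts such that, in each final cell, the total scores $S_i$ satisfy $\mathbb Ee^{-S_i}\le e^{-g_h}$.*

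*Proof.* For $h=0$, use one stage and no message. By (1), $\mathbb Ee^{-s_i}\le1-1/(2K)$.

To pass from $h$ to $h+1$, write $g=g_h$ and $T=2^h$, and set
$$\alpha=\eta\max(g,1),\qquad\delta=\eta\min(g,1)e^{-g},\qquad\tau=\ln(1/\delta).$$
Run the level-$h$ procedure for $\nu$. Its transcript determines the forms used in all its stages. Each score has the form $\psi^{\mathsf T}\Pi\psi$, with the unit vector $\psi=Q^{1/2}x/\sqrt{Q(x)}$ and $\Pi=Q^{-1/2}q_iQ^{-1/2}$, using pseudoinverses. Taking direct sums over the stages gives $S_i=T\operatorname{tr}\rho\Pi_i$, where $D'=DT$ and the $\Pi_i$ are determined by the transcript.

Apply Lemma 2.7 with $\varepsilon=\delta^2$. Append the name of an approximation $\hat f$ to $f_i=\min(\tau,S_i)$. Then run the level-$h$ procedure for $\hat\nu_i\propto\nu_ie^{-\hat f_i}$, and call its total scores $S_i'$.

*Number of transcripts.* Since $1/(2K)\le g\le T$, we have $\eta\le\alpha\le T$ and $\tau/\alpha=\tilde O(1)$. So $v=\tilde O(T/\alpha)$ and $\ln|\mathcal G|=\tilde O(T)$. The numbers of transcripts therefore satisfy $\ln\mathcal N_{h+1}\le2\ln\mathcal N_h+\tilde O(2^h)$, uniformly in $h$.

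*Scores.* Put $Z=\mathbb Ee^{-f_i}$, $\hat Z=\mathbb Ee^{-\hat f_i}$ and $\nu'_i=\nu_ie^{-f_i}/Z$. Both $Z$ and $\hat Z$ are at least $\delta$. So the exceptional indices have measure at most $\delta$ under both $\nu'$ and $\hat\nu$. Also $Z\le e^\alpha\hat Z+\delta^2\le e^{2\alpha}\hat Z$, and symmetrically. Hence $\nu'_i/\hat\nu_i\in[e^{-3\alpha},e^{3\alpha}]$ at all other indices.

If $g\ge1$, then
$$\mathbb E_{\nu'}e^{-S'_i}\le e^{3\alpha-g}+\delta\le e^{-(1-4\eta)g}.$$
If $g<1$, then $\mathbb E_{\nu'}(1-e^{-S_i'})\ge(1-3\eta)(1-e^{-g})-\delta$, so
$$\mathbb E_{\nu'}e^{-S_i'}\le e^{-g}+3\eta g+\delta\le e^{-(1-10\eta)g}.$$
In both cases $Z\le e^{-g}+\delta\le e^{-(1-\eta)g}$. Therefore
$$\mathbb Ee^{-S_i-S_i'}\le Z\,\mathbb E_{\nu'}e^{-S_i'}\le e^{-(2-11\eta)g}.\qquad∎$$

Take $h=H$ and $\nu$ uniform. Since $g_H\ge2^H/(4K)\ge\ln n+2$, every flat has $S_i\ge2$ in every final cell. By (1), a flat meeting the cell would have $S_i\le1$. So all cells avoid all flats, and Lemma 2.4 gives the required size. ∎

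### 2.4 Upper bound part C: Flats of low codimension, one stage

Now every $F_i$ has codimension less than $\sqrt D$. This is where disjointness is used. We first choose well-balanced separating forms. The idea of lowering a few weights until all leverage scores are small comes from Cohen et al. [6].

**Lemma 2.9.** *Suppose $\max_i\nu_i\le1/2$. There are linear forms $u_{ij}$, not all zero, such that for all $i,j,a$:*

- *(a) $u_{ij}\le0$ on the part of $F_i$ in the orthant, and $u_{ij}+u_{ji}=\sum_a\rho_{ija}x_a$ with $\rho_{ija}\ge0$;*
- *(b) $\mathbb E_j\rho_{ija}\le K\,\mathbb E_{i',j}\rho_{i'ja}$;*
- *(c) $u_{ji}^2\le K\,\mathbb E_{i'}u_{ji'}^2$;*
- *(d) $u_{ji}^2\le20D\,Q$, where $Q=\mathbb E_{i',j'}u_{j'i'}^2$.*

*Proof.* For $i\ne j$, the subspace $F_i\cap F_j$ misses the open orthant. So a nonzero form $\sum_a\beta_{ija}x_a$ with $\beta_{ija}=\beta_{jia}\ge0$ vanishes on it. Write this form as $b_{ij}+b_{ji}$, with $b_{ij}$ vanishing on $F_i$ and $b_{ji}$ on $F_j$. In the open orthant, $b_{ij}$ is positive on $F_j$ and zero on $F_i$. Hence it also takes negative values there. Put $b_{ii}=0$ and $\beta_{iia}=0$.

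For variables $c_{ij}=c_{ji}\in[0,1]$ and $\theta_{ia}\in[0,1]$, define
$$u_{ij}=c_{ij}\Big(b_{ij}-\sum_a\tfrac12(1-\theta_{ia})(1+\theta_{ja})\beta_{ija}x_a\Big).$$
Then (a) holds with $\rho_{ija}=c_{ij}\theta_{ia}\theta_{ja}\beta_{ija}$. Moreover, $u_{ij}\ne0$ whenever $i\ne j$ and $c_{ij}=1$.

Fix $\varepsilon>0$, regard the forms as vectors, and put
$$\ell_{ji}=u_{ji}^{\mathsf T}\big(\varepsilon I+\mathbb E_{i'}u_{ji'}u_{ji'}^{\mathsf T}\big)^{-1}u_{ji},\qquad L_{ji}=u_{ji}^{\mathsf T}(\varepsilon I+Q)^{-1}u_{ji}.$$
Give each variable a *load*:
$$\operatorname{load}(c_{ij})=\frac{\ell_{ij}+\ell_{ji}}K+\frac{L_{ij}+L_{ji}}{20D},\qquad\operatorname{load}(\theta_{ia})=\frac{\mathbb E_j\rho_{ija}}{K(\varepsilon+\mathbb E_{i',j}\rho_{i'ja})}.$$
Loads are continuous, and a variable equal to $0$ has load $0$. Replace every variable $w$ by $w+1-\operatorname{load}(w)$, clipped to $[0,1]$. At a Brouwer fixed point of this map, all loads are at most $1$, and every variable less than $1$ has load exactly $1$.

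For each $a$, the mean load of $\theta_{ia}$ is at most $1/K$. So the sets $O_j=\{a:\theta_{ja}<1\}$ satisfy $\mathbb E|O_j|\le D/K$. For fixed $j$, each $u_{ji}$ is a form vanishing on $F_j$ plus a combination of the $x_a$ with $a\in O_j$. Since $\mathbb E_i\ell_{ji}$ is at most the rank of these forms, $\mathbb E_i\ell_{ji}\le\sqrt D+|O_j|$. Likewise $\mathbb EL_{ji}\le D$.

The mean load of $c_{ij}$ is therefore at most $2(\sqrt D+D/K)/K+1/10<1/2$. The pairs with $i=j$ have measure at most $1/2$. Hence $c_{ij}=1$ for some $i\ne j$.

Let $\varepsilon\to0$ along a subsequence on which this pair is fixed and all variables converge. In the limit, the bounds on the loads give (b), (c) and (d). ∎

Take these forms, and cut by the hyperplanes of Lemma 2.5 for $Q$, with $\xi=1/(2000D)$. In each cell of this arrangement in the orthant, fix a point $x$, scaled so that $\mathbb E|u_{ji}(x)|=1$. Put $M_j=\mathbb E_i|u_{ji}(x)|$.

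A mean square is at most the maximum absolute value times the mean absolute value. So (c) and (d) give
$$|u_{ji}(x)|\le KM_j,\qquad |u_{ji}(x)|\le20D,\qquad Q(x)\le20D.\tag2$$
Using positive and negative parts, define the nonnegative numbers
$$R_i=\mathbb E_j(u_{ij}+u_{ji})(x),\qquad P_i^{\pm}=\mathbb E_j\big(u_{ji}(x)\big)_{\pm}.$$

Suppose $F_i$ meets the cell at $y$. By (a), $u_{ij}(y)\le0\le u_{ji}(y)$ for all $j$. By Lemma 2.5, (d) and (2), each form changes by at most $1/100$ between $x$ and $\gamma y$. Hence
$$R_i\le P_i^++\tfrac1{100}\quad\text{and}\quad P_i^-\le\tfrac1{100}\qquad\text{if $F_i$ meets the cell.}\tag3$$

On the other hand, $\mathbb ER_i=2\mathbb E(P_i^+-P_i^-)$ and $\mathbb E(P_i^++P_i^-)=1$. So
$$Y_i=R_i-\tfrac32P_i^++\tfrac52P_i^-$$
has mean $1/2$. By (b), $R_i\le2K$, and by (2), $P_i^-\le K$. Thus $Y_i\le5K$. Splitting into dyadic ranges, we find a power of two $\lambda\in[1/4,5K]$ with
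$$\nu\{i:Y_i\ge\lambda\}\ge\frac1{8\lambda\log_2(40K)}.\tag4$$

These flats can be told apart from the flats in (3) by a short message. Put $\delta=D^{-5}$.

**Lemma 2.10.** *For each cell there is a random string of $\tilde O(K/\lambda)$ bits with the following property. By a rule that does not depend on the cell, it yields estimates of all $R_i,P_i^+,P_i^-$. For each $i$, with probability at least $1-\delta/4$, each of these three numbers $X$ is estimated within $(X+\lambda)/100$.*

*Proof.* The string begins with $\lambda$. Let $\kappa>0$ be a small absolute constant. "With high probability" will mean with failure probability at most $D^{-20}$. We use the following Chernoff bound. An average of $N$ independent variables in $[0,B]$ with mean $\mu$ is within $\kappa\mu+\beta$ of $\mu$, except with probability $2\exp(-\Omega(\kappa\beta N/B))$.

*Step 1: estimating $R_i$.* Put $\bar\rho_a=\mathbb E\rho_{ija}$ and $\bar R=\sum_a\bar\rho_ax_a=\mathbb ER_i\le2$. Send $\bar R$ to accuracy $D^{-2}$. If $\bar R>0$, also send $\tilde O(K/\lambda)$ independent coordinates $a$, drawn with probabilities $\bar\rho_ax_a/\bar R$. The variable $\bar R\,\mathbb E_j\rho_{ija}/\bar\rho_a$ has mean $R_i$, and lies in $[0,2K]$ by (b). Its sample mean is the required estimate.

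*Step 2: a single $j$.* Fix $j$ with $M_j>0$, and $t$ with $\Omega(1)\le t\le O(K)$. We show that $\tilde O(K/t)$ bits determine each $u_{ji}(x)/M_j$ within $t$, with high probability. The covering estimate used here is of the type found in [4].

Factor out the common kernel of the forms $u_{ji}$, and use the Euclidean norm $\|z\|^2=\mathbb E_iu_{ji}(z)^2$. By (c), each $u_{ji}$ has dual norm at most $\sqrt K$. The set $B_j=\{z:\mathbb E_i|u_{ji}(z)|\le1\}$ contains $x/M_j$, and $|u_{ji}|\le K$ on it.

For a standard Gaussian vector $g$, any $z\in B_j$, and $\Lambda=2\sqrt{K\ln K}$,
$$\langle g,z\rangle=\mathbb E_i\,u_{ji}(g)u_{ji}(z)\le\Lambda+K\,\mathbb E_i(|u_{ji}(g)|-\Lambda)_+ .$$
The right side has expectation at most $\Lambda+1$. Sudakov's inequality [16] says that a set of Gaussian width $w$ has an $s$-net of size $\exp(O(w^2/s^2))$. So $B_j$ has a $\sqrt t$-net of size $\exp(\tilde O(K/t))$. Send a net point nearest to $x/M_j$.

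Round the remaining difference to a vector $e$ whose coordinates, in a fixed orthonormal basis, are multiples of $D^{-3}$. The rounding error is negligible, and $\|e\|^2\le2t$. Send $\|e\|^2$. If $e\ne0$, send independent pairs $(l,e_l)$, with $l$ drawn with probability $e_l^2/\|e\|^2$. Each of these items costs $O(\log D)$ bits.

The variable $(u_{ji})_l\|e\|^2/e_l$ has mean $u_{ji}(e)$ and variance at most $2Kt$. A median of $O(\log D)$ averages, each of $O(K/t)$ samples, has error at most $t/2$ with high probability.

*Step 3: estimating $P_i^\pm$.* There are $D^{O(d)}$ chosen points $x$ and at most $r^2$ indices $i$. By (2), Hoeffding's inequality and a union bound, there is one list $J$ of $D^{O(1)}$ indices such that the average of $(u_{ji}(x))_\pm$ over $j\in J$ is within $\kappa$ of $P_i^\pm$, for all these $x$ and $i$. In particular, the average of $M_j$ over $J$ is within $2\kappa$ of $1$.

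Draw $j$ from $J$ with probability proportional to $M_j$, and put $y=u_{ji}(x)/M_j\in[-K,K]$. The expectation $\mu$ of $y_+$ is within $O(\kappa)(P_i^++\lambda)$ of $P_i^+$.

Consider the thresholds $t_l=\kappa\lambda(1+\kappa)^l\le2K$, for $l\ge0$. Their number $L$ is $O(\log D)$. For each $l$, draw $\Theta(t_l\lambda^{-1}\log^2D)$ independent indices $j$. Send their positions in $J$, together with the strings of Step 2 for accuracy $\kappa t_l$. This costs $\tilde O(K/\lambda)$ bits for each threshold.

Let $p_l$ be the fraction of these samples whose estimated $y$ exceeds $t_l$. With high probability all the estimates of Step 2 are accurate, up to a union bound over $\tilde O(K)$ samples, and
$$(1-\kappa)\Pr[y>(1+\kappa)t_l]-\frac{\kappa\lambda}{Lt_l}\ \le\ p_l\ \le\ (1+\kappa)\Pr[y>(1-\kappa)t_l]+\frac{\kappa\lambda}{Lt_l}.$$
For every real $w\le2K$, the sum $\kappa\sum_{l:\,t_l<w}t_l$ lies between $w_+-\kappa\lambda$ and $(1+\kappa)w_+$. Apply this to $w=y/(1\pm\kappa)$ and take expectations. It follows that $\kappa\sum_lt_lp_l$ is within $O(\kappa)(\mu+\lambda)$ of $\mu$.

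The same method applied to $-y$ estimates $P_i^-$. A sufficiently small $\kappa$ gives the stated accuracy, and the total failure probability for each $i$ is below $\delta/4$. ∎

**Lemma 2.11.** *For every $\nu$ there are $D^{O(1)}$ hyperplanes, and a rule assigning a set $A\subseteq[n]$ to each binary string, with the following property. For each cell of the hyperplanes in the orthant, and each finite measure $\omega$ on the flats meeting that cell, some string has length $\tilde O(K)\,\nu(A)$ and satisfies*
$$\nu(A)=\Omega\big(1/(K\log K)\big),\qquad\omega(A)\le\delta\,\omega([n]).$$

*Proof.* If some $\nu_i>1/2$, use one hyperplane containing $F_i$, and $A=\{i\}$. Otherwise use the hyperplanes above and the estimates of Lemma 2.10, marked with hats. Let
$$A=\{i:\ 1.1\hat R_i-1.4\hat P_i^++3\hat P_i^->\lambda/2\}.$$
When the estimates for $i$ are accurate, the left side lies between
$$Y_i-0.055\lambda\qquad\text{and}\qquad1.111R_i-1.386P_i^++3.03P_i^-+0.055\lambda .$$
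So $i\in A$ if $Y_i\ge\lambda$. By (3) and $\lambda\ge1/4$, we have $i\notin A$ if $F_i$ meets the cell.

By Markov's inequality, with probability at least $1-1/4-\delta/2$, we have $\omega(A)\le\delta\omega([n])$ and $A$ contains at least half of the measure in (4). Choose such a string. By (4), its length $\tilde O(K/\lambda)$ is $\tilde O(K)\nu(A)$. ∎

### 2.5 Upper bound part D: Flats of low codimension, counting the cells

We iterate Lemma 2.11 with multiplicative weights. Keep counters $a_i$, initially $0$, which are determined by the transcript.

In each stage, take $\nu_i\propto2^{-a_i}$ and cut by the hyperplanes of Lemma 2.11. In each resulting cell, put $\omega_i=2^{a_i}$ for the flats that meet the cell, and $\omega_i=0$ for the others. Append the string given by the lemma, and increase $a_i$ by one for every $i\in A$. Stop when $\Phi=\sum_i2^{-a_i}$ falls below $1/(3n)$.

Initially $\Phi=n$, and each stage multiplies $\Phi$ by $1-\nu(A)/2$. So along any branch,
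$$\sum_{\text{stages}}\nu(A)\le2\ln(3n^2)+1=O(D^4).$$
There are therefore $O(D^4K\log K)\le D^5$ stages. The messages have total length $\tilde O(KD^4)$, also when written in self-delimiting form. Lemma 2.4 gives $r^{\tilde O(K)}$ cells.

Finally, consider the sum of $2^{a_i}$ over the flats that meet the current cell. It starts at $n$ and grows by a factor of at most $1+\delta$ per stage. So it ends below $3n$. But when the procedure stops, every flat has $2^{a_i}>3n$. Hence no flat meets a final cell.

This proves Proposition 2.3, and with it Theorems 2.1 and 2.2. ∎

## 3. Open Questions

### 3.1 The logarithmic factor

The exponent for simplices lies between $\sqrt{2d}-2$ and $\sqrt d\log^{O(1)}d$. Is it $\Theta(\sqrt d)$? The method above loses logarithms in both ranges of codimension.

### 3.2 Small dimensions

The constants in Section 2 are very large, and the new exponent is below $d-1$ only for large $d$. In particular, we do not determine the worst-case BSP size in $\mathbb R^4$.

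### 3.3 General convex toppings

Theorem 1.1 places the exponent between about $d/6$ and $2d$, and the right constant is open. The construction forces many blanks, but we have not shown that they lie in different components of the uncovered space. Can $m$ interior-disjoint convex bodies leave $m^{\Omega(d)}$ holes?
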